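\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,mathtools,mathrsfs,esint,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\PSH}{\mathrm{PSH}_0}
\newcommand{\dive}{\mathrm{div}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Prob}{\mathscr{P}(X)}
\newcommand{\eps}{\varepsilon}

\title{From interacting diffusions to K\"ahler--Einstein metrics via $\Gamma$-convergence}
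\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ Brownian particles on a polarized complex manifold $(X,L)$ that interact through the logarithm of the Slater determinant of $H^0(X,kL)$. Berman and \"Onnheim proposed this system as a dynamical construction of K\"ahler--Einstein metrics. They treated its real analogue and left the complex case open. We prove propagation of chaos in every dimension and at every inverse temperature $\beta>-\delta(L)$, where $\delta(L)$ is the stability threshold. The limit is a drift-diffusion equation coupled to the complex Monge--Amp\`ere equation, and we show that it has global smooth solutions in the same range. On canonically polarized manifolds and on uniformly K-stable Fano manifolds, the convergence is uniform in time and the particles approach the K\"ahler--Einstein volume form. The proof treats the particles as players in a potential game. It combines the $\Gamma$-convergence of the potentials with an inequality for a single player.
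\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study a system of $N$ diffusing particles on a complex projective manifold. Our aim is to show that, as $N\to\infty$, it follows a deterministic equation whose stationary states are twisted K\"ahler--Einstein metrics.

We begin with the particles. Let $X$ be a compact connected complex manifold of dimension $n$. Let $L$ be an ample line bundle with a Hermitian metric $|\cdot|$ whose curvature $\omega\in c_1(L)$ is a K\"ahler form. The operators $\nabla$, $\dive$ and $\Delta$ are those of $\omega$. We set $dV=\omega^n/\int_X\omega^n$ and identify a measure with its density with respect to $dV$. For $k\ge1$, let $N=\dim H^0(X,kL)$, choose an orthonormal basis $s_1,\dots,s_N$ in $L^2(dV)$, and define
\[
f_N(x)=\frac1k\log\big|\det\big(s_a(x_i)\big)_{a,i}\big|^2,\qquad x=(x_1,\dots,x_N)\in X^N .
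\]
The limit $N\to\infty$ always means $k\to\infty$. Fix $\beta\in\mathbb R$, a function $U\in C^\infty(X)$ and a smooth positive probability density $\mu_0$. The particles start independently with law $\mu_0$ and evolve by
\begin{equation}\label{eq:sde}
dx_i=\nabla_{x_i}\big(\beta f_N(x)+U(x_i)\big)\,dt+\sqrt2\,dB_i ,
\end{equation}
where the $B_i$ are independent Brownian motions on $X$. The drift is singular where the determinant vanishes, and Section~\ref{sec:dirichlet} gives the precise meaning of \eqref{eq:sde}. We write $\rho^N_t$ for the law at time $t$ and $\nu_x=\frac1N\sum_i\delta_{x_i}$ for the empirical measure.

The system is noisy gradient play in a potential game. For almost every $x$ there is, up to a phase, a unique section $s$ of $kL$ with $\sup|s|=1$ that vanishes at $x_1,\dots,x_{N-1}$. Put
\[
\psi_x=\tfrac1k\log|s|^2=f_N(x_1,\dots,x_{N-1},\cdot)-\sup_X f_N(x_1,\dots,x_{N-1},\cdot).
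\]
The last player pays $-\beta\psi_x(x_N)-U(x_N)$, and the other costs are defined by symmetry. The function $-\beta f_N-\sum_iU(x_i)$ is an exact potential for this game.

The expected limit is
\begin{equation}\label{eq:pde}
\partial_t\mu=\Delta\mu-\dive\big(\mu\nabla(\beta\phi+U)\big),\qquad \MA(\phi):=\frac{(\omega+dd^c\phi)^n}{\int_X\omega^n}=\mu .
\end{equation}
It is formally the Wasserstein gradient flow of the free energy $\cG$ defined in \eqref{eq:G}, a twisted Mabuchi functional. Its stationary states solve $\MA(\phi)=c\,e^{\beta\phi+U}$ for a constant $c$.

\begin{definition}
\emph{Entropic propagation of chaos} holds on a time interval $J$ if
\[
\lim_{N\to\infty}\ \sup_{t\in J}\ \frac1N\Ent\big(\rho^N_t\,|\,\mu_t^{\otimes N}\big)=0 .
\]
\end{definition}

By subadditivity of entropy and Pinsker's inequality, this implies that the law of any $l$ particles is asymptotic to $\mu_t^{\otimes l}$ in total variation, uniformly on $J$. In particular $\nu_x\to\mu_t$ in probability.

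The invariant measures of \eqref{eq:sde} are Berman's point processes \cite{Ber17,Ber18}. Berman and \"Onnheim \cite{BO} introduced the dynamical version of that construction. They proved the mean field limit for the real analogue, which corresponds to toric varieties and has a semiconvex interaction. They left the complex setting open. There the interaction is a genuine $N$-body function, it has no convexity, and it is singular along a divisor of degree $k$ in each variable.

\subsection{Contributions of this work}

We address the following question.
\begin{quote}\em
Does \eqref{eq:pde} have global solutions, do the particles \eqref{eq:sde} follow them, and do they find the K\"ahler--Einstein metric?
\end{quote}
Let $\delta=\delta(L)>0$ be the stability threshold of \cite{FO,BJ}. We use two hypotheses.
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H1} $\beta>-\delta$.
\item\label{H2} $\cG$ has a unique minimizer $\mu_\infty$, and $\mu_\infty$ is the only smooth positive stationary solution of \eqref{eq:pde}.
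\end{enumerate}

\begin{theorem}\label{thm:main}
Assume \ref{H1}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Equation \eqref{eq:pde} has a unique smooth positive solution $(\mu_t)_{t\ge0}$ starting from $\mu_0$. The functions $\log\mu_t$ are bounded in every $C^l(X)$, uniformly in $t$.
\item The system \eqref{eq:sde} is well defined for large $N$, and entropic propagation of chaos holds on every bounded interval $[0,T]$.
\item If \ref{H2} also holds, then $\mu_t\to\mu_\infty$ in $C^\infty(X)$, and entropic propagation of chaos holds on $[0,\infty)$.
\end{enumerate}
\end{theorem}

The potential-game viewpoint comes from the work of Machado, Mazanti and Pfeiffer \cite{MMP} on static games with pairwise interaction. They prove that the $N$-player potentials $\Gamma$-converge, using independent samples as recovery sequences. They then reach equilibria that do not minimize the potential, by averaging the optimality conditions of the individual players and recognizing the first variation of the limit potential. That second step requires a bounded continuous interaction.

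Our argument for a trajectory has a similar outline. Theorem~\ref{thm:cost} takes the place of continuity: outside a superexponentially small event, the function $\psi_x$ seen by one player is close to the solution of the Monge--Amp\`ere equation. Theorem~\ref{thm:gamma} gives $\Gamma$-convergence of the free energies in a form that keeps track of $\psi_x$. Lemma~\ref{lem:player} is the inequality for one player. Averaged over the players, it closes a Gronwall argument.

Part (i) rests on a separate observation. A bound on the entropy makes the drift small in a scale-critical Morrey norm, for either sign of $\beta$.

\subsection{Related work}

\subsubsection*{Equilibrium theory}
For $\beta>0$, Berman \cite{Ber17} proved a large deviation principle for the invariant measures, using the $\Gamma$-convergence of the determinantal energy and the results of \cite{BB}. For $-\delta<\beta<0$, the finiteness of these measures and their asymptotics belong to his conjectures on Gibbs stability; see \cite{Ber18,Ber21,ABS,XZ}. The dynamics cannot be set up without such static estimates, so Section~\ref{sec:static} and the appendix prove the ones we need. They serve here as tools for Theorem~\ref{thm:main}. The $\bar\partial$-argument in the appendix is modelled on effective proofs of the openness conjecture \cite{Bern,GZh}.

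\subsubsection*{Mean field limits}
The use of $\Gamma$-convergence for gradient flows goes back to Sandier and Serfaty \cite{SS}. Our Lyapunov functional is a version of the modulated free energy of Bresch, Jabin and Wang \cite{BJW}, which builds on the modulated energy \cite{Ser}. See \cite{CRS} for the attractive logarithmic gas over long times. Those works use commutator estimates for pair interactions, and Lemma~\ref{lem:player} replaces them here. We know of no earlier mean field limit for \eqref{eq:sde}, and of no global existence theorem for \eqref{eq:pde}, on a compact manifold of dimension $n\ge2$.

\subsubsection*{Singular drifts}
Linear parabolic equations with a drift that is small in a critical Morrey space are studied in \cite{Kin}. Lemma~\ref{lem:drift} shows that the nonlinear drift in \eqref{eq:pde} is of this type.

\subsection{Examples}

\subsubsection*{Repulsive interaction}
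If $\beta\ge0$, both hypotheses hold. A stationary solution exists by the Aubin--Yau theorem \cite{Yau}, and identity \eqref{eq:modul} shows that any stationary solution is the unique minimizer of $\cG$. Take $L=K_X$ ample, $\beta=1$ and $dd^cU=\mathrm{Ric}\,\omega+\omega$. Then $\mu_\infty$ is the normalized K\"ahler--Einstein volume form.

\subsubsection*{Fano manifolds}
Take $L=-K_X$, $\beta=-1$ and $dd^cU=\mathrm{Ric}\,\omega-\omega$. Then \ref{H1} is uniform K-stability \cite{FO,BJ}. It implies \ref{H2}, with $\mu_\infty$ the K\"ahler--Einstein volume form \cite{BM,BBEGZ}. In this example and the previous one, $\nu_x\to\mu_\infty$ in probability as $N,t\to\infty$, with no relation between $N$ and $t$. For $L=-K_X$ and $\beta<-\delta$, the invariant measure has infinite mass when $N$ is large \cite{FO}, so \ref{H1} is the natural range.

\subsubsection*{The sphere}
On $\mathbb P^1$, the function $f_N$ is the logarithmic pair interaction. For $\beta<0$, \eqref{eq:pde} is then the Keller--Segel equation, and \ref{H1} says that the mass is subcritical.

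\subsection{Organization of this paper}
Section~\ref{sec:prelim} lists the results we quote. Section~\ref{sec:static} treats the potential structure and its $\Gamma$-limit. Section~\ref{sec:pde} proves part (i) of Theorem~\ref{thm:main}, and Section~\ref{sec:conv} proves parts (ii) and (iii). Section~\ref{sec:concl} states what remains open.

\section{Preliminaries in pluripotential theory and diffusion}\label{sec:prelim}

We give $\Prob$ the weak topology. We write $\Ent(\nu|\mu)=\int\log\frac{d\nu}{d\mu}\,d\nu$, and $\Ent(\nu)$ when the reference measure is $dV$ or $dV^{\otimes N}$. For a probability measure $\nu$ and a finite measure $\mu$,
\begin{equation}\label{eq:gibbs}
\int g\,d\nu\le\Ent(\nu|\mu)+\log\int e^g\,d\mu .
\end{equation}
By Sanov's theorem, if $a<\Ent(\nu)$, then $\nu$ has a neighbourhood $\mathcal U$ with $dV^{\otimes N}\{\nu_x\in\mathcal U\}\le e^{-aN}$ for large $N$. The norm of $L^p(dV)$ is $\|\cdot\|_p$.

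\subsection{Pluripotential theory}

Let $\cH$ be the set of smooth $\chi$ with $\omega_\chi=\omega+dd^c\chi>0$. Let $\PSH$ be the set of $\omega$-plurisubharmonic ($\omega$-psh) functions with supremum $0$, with the $L^1$ topology. Let $\cE$ be the Monge--Amp\`ere energy, the primitive of $\MA$ on $\cH$ with $\cE(0)=0$. It extends to all $\omega$-psh functions, with values in $[-\infty,\infty)$, by continuity along decreasing sequences. Define
\begin{equation}\label{eq:G}
E(\nu)=\sup_{\chi\in\cH}\Big(\cE(\chi)-\int\chi\,d\nu\Big),\qquad
\cG(\nu)=\Ent(\nu)+\beta E(\nu)-\int U\,d\nu ,
\end{equation}
with $\cG=+\infty$ where $\Ent=+\infty$. We use the following facts; \cite{GZ} is a general reference.

\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P1} $\PSH$ is compact, and all $L^p$ topologies with $p<\infty$ agree on it. For continuous $\chi$, the map $\psi\mapsto\sup(\psi-\chi)$ is continuous on $\PSH$. Each $\psi\in\PSH$ is a decreasing limit of elements of $\cH$, and is integrable for every measure of finite entropy.
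\item\label{P2} If $\Ent(\nu)<\infty$, then $\psi\mapsto\cE(\psi)-\int\psi\,d\nu$ has a unique maximizer $\phi_\nu$ in $\PSH$. The maximum is $E(\nu)$, we have $\MA(\phi_\nu)=\nu$, and $\phi_\nu$ has zero Lelong numbers \cite{BBGZ,GZ}. The maps $E$ and $\nu\mapsto\phi_\nu$ are continuous on each compact set $\{\Ent\le R\}$ \cite{BBEGZ}.
\item\label{P3} If $\psi_j\to\psi$ in $\PSH$ and $\psi$ has zero Lelong numbers, then $e^{-M\psi_j}\to e^{-M\psi}$ in $L^1$ for every $M>0$. This follows from Skoda's theorem and \cite{DK}.
\item\label{P4} For $0<\gamma<\delta$, the integrals $\int e^{-\gamma(\chi-\cE(\chi))}dV$ are bounded on $\cH$ \cite{Zh}. By \eqref{eq:gibbs}, $\gamma E\le\Ent+C_\gamma$.
\item\label{P5} For $\chi\in\cH$, put $\|s\|_\chi^2=\int|s|^2e^{-k\chi}dV$. Then $|s|^2e^{-k\chi}\le C_\chi N\|s\|_\chi^2$ pointwise. Moreover, $\frac1{kN}\log\det(\langle s_a,s_b\rangle_\chi)\to-\cE(\chi)$ \cite{BB}.
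\end{enumerate}
Under \ref{H1}, \ref{P2} and \ref{P4} show that $\cG$ is lower semicontinuous and that $\cG\ge c\,\Ent-C$ with $c>0$.

\subsection{The heat semigroup}

Let $P_\tau=e^{\tau\Delta}$, with kernel $p_\tau$, and let $0<\tau\le1$. We use the usual smoothing estimates in Sobolev and H\"older spaces \cite{Lun}. In particular, for $\sigma\in(0,2)\setminus\{1\}$,
\begin{equation}\label{eq:holder}
\|g\|_{C^\sigma}\asymp\|g\|_\infty+\sup_{0<\tau\le1}\tau^{1-\sigma/2}\|\Delta P_\tau g\|_\infty .
\end{equation}
For non-integer $\sigma>0$, vector fields $Y_s$ and $0\le t-t_0\le1$,
\begin{equation}\label{eq:schauder}
\Big\|\int_{t_0}^tP_{t-s}\dive\,Y_s\,ds\Big\|_{C^{\sigma+1}}\le C\sup_s\|Y_s\|_{C^\sigma}.
\end{equation}
Integrating the Li--Yau inequality gives $\int|\nabla_yp_\tau(x,y)|^2/p_\tau(x,y)\,dV(y)\le C/\tau$.

\subsection{The particle system}\label{sec:dirichlet}

Put $E_N=-f_N/N$ and define
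\[
\pi_N=e^{\beta f_N+\sum_iU(x_i)}\,dV^{\otimes N},\qquad \cG_N(\rho)=\frac1N\Ent(\rho|\pi_N).
\]
We do not normalize $\pi_N$. Under \ref{H1} it is finite for large $N$, by Proposition~\ref{prop:Z} below. That proposition and \eqref{eq:gibbs} also show that $E_N$ is $\rho$-integrable whenever $\cG_N(\rho)<\infty$. In that case
\[
\cG_N(\rho)=\tfrac1N\Ent(\rho)+\beta\,\E_\rho E_N-\E_\rho\int U\,d\nu_x .
\]

The density of $\pi_N$ is continuous and positive outside a divisor. Hence the form $\int|\nabla g|^2d\pi_N$ on $C^\infty(X^N)$ is closable. Its closure is a regular, strongly local, conservative Dirichlet form. The associated diffusion \cite{FOT} solves \eqref{eq:sde} away from the divisor, and we take it as the definition of the system.

The law $\rho^N_t=h_t\pi_N$ is symmetric, and $\sqrt{h_t}$ is in the domain of the form for almost every $t$. Write $(\xi_1,\dots,\xi_N)=2\nabla\sqrt{h_t}/\sqrt{h_t}$, and let $\E_t$ be expectation under $\rho_t^N$. For $t_0\le t$ and smooth $\Psi(t,x)$,
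\begin{gather}
\cG_N(\rho^N_t)+\int_{t_0}^t\E_s|\xi_N|^2\,ds\le\cG_N(\rho^N_{t_0}),\label{eq:diss}\\
\frac{d}{dt}\E_t\Psi=\E_t\Big[\partial_t\Psi-\sum_i\nabla_{x_i}\Psi\cdot\xi_i\Big]\quad\text{in integrated form.}\label{eq:weak}
\end{gather}
These are standard for symmetric diffusion semigroups. If the initial density with respect to $\pi_N$ is bounded above and away from zero, they follow from the chain rule. In general one truncates that density. The square roots then converge strongly in $L^2$ and their gradients converge weakly, which suffices to pass to the limit.

\section{Potential structure and $\Gamma$-convergence}\label{sec:static}

\begin{definition}
A sequence of Borel sets $\mathcal B_N\subset X^N$ is \emph{negligible near} $\nu\in\Prob$ if, for every $R$, there is a neighbourhood $\mathcal U$ of $\nu$ such that $dV^{\otimes N}(\mathcal B_N\cap\{\nu_x\in\mathcal U\})\le e^{-RN}$ for large $N$.
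\end{definition}

By Sanov's theorem, every sequence is negligible near a measure of infinite entropy.

\subsection{The cost of one player}

The first variation of $E$ at $\nu$ is $-\phi_\nu$. The next result says that a single player sees this first variation.

\begin{theorem}\label{thm:cost}
If $\Ent(\nu)<\infty$ and $\eps>0$, then $\{\|\psi_x-\phi_\nu\|_1\ge\eps\}$ is negligible near $\nu$.
\end{theorem}

\begin{proof}
Suppose not. Cover $\PSH$ by finitely many small balls, let the radii tend to zero, and extract a subsequence. This gives $R>0$, an element $\psi\ne\phi_\nu$ of $\PSH$, and Borel sets $\Omega_N$ with $dV^{\otimes N}(\Omega_N)\ge e^{-RN}$, such that $\nu_x\to\nu$ and $\psi_x\to\psi$ uniformly for $x\in\Omega_N$.

\emph{Step 1: a small space of sections.} By \ref{P2}, some $\chi\in\cH$ satisfies $\cE(\psi)-\int\psi\,d\nu<\cE(\chi)-\int\chi\,d\nu$. By \ref{P1}, there is then $v\in\cH$ with $v>\psi$ and
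\begin{equation}\label{eq:gap}
\cE(v)-\cE(\chi)<\int(\psi-\chi)\,d\nu .
\end{equation}
Choose a basis $(e_a)$ of $H^0(X,kL)$ that is orthonormal for $\|\cdot\|_v$ and orthogonal for $\|\cdot\|_\chi$. Write $\|e_a\|_\chi^2=e^{k\lambda_a}$, so that $|\lambda_a|\le\|v-\chi\|_\infty$. Along a further subsequence, $\frac1N\sum_a\delta_{\lambda_a}$ converges to a probability measure $\sigma$. By \ref{P5}, its mean is $\cE(v)-\cE(\chi)$.

By \eqref{eq:gap}, the inequality $\sigma([c,\infty))\ge\nu\{\psi-\chi>c\}$ cannot hold for all $c$. So there are $c\in\mathbb R$ and $h>0$ such that
\[
\nu(A_0)>\sigma([c,\infty))+3h,\qquad A_0=\{\psi-\chi>c+h\}.
\]
Let $\mathcal S$ be the span of the $e_a$ with $\lambda_a\ge c$. For large $N$, $\dim\mathcal S\le(\sigma([c,\infty))+h)N$.

Fix $\eta\in(0,\frac12)$ and an open set $A\supset A_0$ with $dV(A\setminus A_0)\le\eta$. Let $J=J(x)$ be the set of indices $i<N$ with $x_i\in A$. Since $A$ is open, for large $N$ and $x\in\Omega_N$ we have
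\begin{equation}\label{eq:count}
|J|\ge\dim\mathcal S+hN .
\end{equation}

\emph{Step 2: projection onto $\mathcal S$.} For a section $t$, put $[t]=|t|\,e^{-k(\chi+c)/2}$ and
\[
Z(t)=\{y\in A:[t](y)\le N^2\}.
\]
Let $x\in\Omega_N$, and write $\psi_x=\frac1k\log|s|^2$. For large $N$ we have $\psi_x\le v$ by \ref{P1}, so $\|s\|_v\le1$. Decompose $s=s'+s''$ in the basis $(e_a)$, with $s'\in\mathcal S$. Then $\|s''\|_\chi^2\le e^{kc}$, and \ref{P5} gives $[s'']\le N$ on $X$.

As $s$ vanishes at $x_1,\dots,x_{N-1}$, we get $[s'](x_i)\le N$ for $i<N$. On $Z(s')\cap A_0$ we have $[s]\le2N^2$. Since $\log N=o(k)$, this gives $\psi_x\le\psi-h/2$ on that set. But $\psi_x\to\psi$ in $L^1$, so $dV(Z(s'))\le2\eta$ for large $N$.

\emph{Step 3: the surplus points are unlikely.} For $i\in J$, consider evaluation at $x_i$ as a linear form on $\mathcal S$, scaled so that its modulus at $t$ is $[t](x_i)$. Choose $J_0\subset J$ indexing a basis of the span of these forms, of maximal volume. By Cramer's rule, every other form is a combination of the chosen ones with coefficients of modulus at most $1$. Therefore
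\begin{equation}\label{eq:cramer}
t\in\mathcal S\ \text{ and }\ [t](x_i)\le N\text{ for }i\in J_0\quad\Longrightarrow\quad x_j\in Z(t)\text{ for }j\in J .
\end{equation}

Fix the pair $J_0\subset J$ and the points $(x_i)_{i\in J_0}$. Consider all configurations in $\Omega_N$ with these data. If there is one, let $t$ be its section $s'$. Then \eqref{eq:cramer}, applied to \emph{every} such configuration with this one section $t$, shows that $x_j\in Z(t)$ for $j\in J\setminus J_0$. By \eqref{eq:count} and Step 2, this slice has measure at most $(2\eta)^{hN}$.

There are at most $3^N$ pairs $J_0\subset J$. By Fubini's theorem, $dV^{\otimes N}(\Omega_N)\le3^N(2\eta)^{hN}$. Since $h$ does not depend on $\eta$, this is a contradiction for small $\eta$.
\end{proof}

\subsection{$\Gamma$-convergence of the potentials}

Part (a) of the next proposition is the known lower bound \cite{BB,Ber17}. Part (b) says that almost any sample is a recovery sequence.

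\begin{proposition}\label{prop:energy}
\textup{(a)} For $\chi\in\cH$, we have $E_N(x)\ge\cE(\chi)-\int\chi\,d\nu_x-o(1)$, uniformly in $x$.

\textup{(b)} If $\Ent(\nu)<\infty$ and $\eps>0$, then $\{E_N>E(\nu)+\eps\}$ is negligible near $\nu$.
\end{proposition}

\begin{proof}
Let $B_j(y)$ be the maximum of $|s(y)|^2e^{-k\chi(y)}$ over the sections with $\|s\|_\chi\le1$ that vanish at $x_1,\dots,x_{j-1}$. Pass to a $\|\cdot\|_\chi$-orthonormal basis and apply Gram--Schmidt to the columns of the determinant. With \ref{P5}, this gives
\begin{equation}\label{eq:GS}
E_N(x)=\cE(\chi)-\int\chi\,d\nu_x-\frac1{kN}\sum_{j=1}^N\log B_j(x_j)+o(1),
\end{equation}
where $o(1)$ does not depend on $x$. Since $B_j\le C_\chi N$, part (a) follows.

For (b), fix $M>0$. By \ref{P1}--\ref{P3}, there are $\chi\in\cH$ and a neighbourhood $\mathcal V$ of $\phi_\nu$ in $\PSH$ such that
\[
\psi\le\chi\quad\text{and}\quad\int e^{M(\chi-\psi)}dV\le2\qquad\text{for all }\psi\in\mathcal V .
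\]
If $\psi_x\in\mathcal V$, the section defining $\psi_x$ competes in the definition of every $B_j$. Hence $\int B_j^{-M/k}dV\le2$. This last condition involves only $x_1,\dots,x_{j-1}$. Integrating in the order $x_N,\dots,x_1$, we obtain
\[
\int_{\{\psi_x\in\mathcal V\}}\prod_jB_j(x_j)^{-M/k}\,dV^{\otimes N}\le2^N .
\]
For $\nu_x$ near $\nu$, we have $\cE(\chi)-\int\chi\,d\nu_x\le E(\nu)+\eps/4$. By \eqref{eq:GS} and Markov's inequality, the event that $\nu_x$ is near $\nu$, $\psi_x\in\mathcal V$ and $E_N>E(\nu)+\eps$ has probability at most $2^Ne^{-MN\eps/2}$. Now $M$ is arbitrary, and $\{\psi_x\notin\mathcal V\}$ is negligible near $\nu$ by Theorem~\ref{thm:cost}.
\end{proof}

We also need to control very large values of $E_N$. The proof of this bound uses a different technique and is given in Appendix~\ref{app}.

\begin{proposition}\label{prop:Z}
For $0<\gamma<\delta$ there is $C$ such that $\int e^{\gamma NE_N}dV^{\otimes N}\le C^N$ for large $N$.
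\end{proposition}

\begin{theorem}\label{thm:gamma}
Assume \ref{H1}.

\textup{(a)} Let $\mathscr C$ be a relatively compact set of continuous functions on $\Prob\times\PSH$. Then
\[
\cG_N(\rho)\ge\E_\rho\Phi(\nu_x,\psi_x)+\inf_{\Ent(\nu)<\infty}\big\{\cG(\nu)-\Phi(\nu,\phi_\nu)\big\}-o(1),
\]
uniformly over $\Phi\in\mathscr C$ and over probability densities $\rho$ on $X^N$.

\textup{(b)} If $\mu$ is a smooth probability density, then $\cG_N(\mu^{\otimes N})\to\cG(\mu)$.
\end{theorem}

\begin{proof}
(a) Both terms involving $\Phi$ are $1$-Lipschitz for the uniform norm, so we may fix $\Phi$. By \eqref{eq:gibbs}, it is enough to show that
\[
\limsup_N\frac1N\log\int e^{N\Phi(\nu_x,\psi_x)}d\pi_N\le\sup_\nu\big\{\Phi(\nu,\phi_\nu)-\cG(\nu)\big\}.
\]
By compactness, it suffices to estimate the $\pi_N$-mass of $\{(\nu_x,\psi_x)\in\mathcal N\}$ for a small neighbourhood $\mathcal N$ of each point $(\nu,\psi)$.

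By Propositions~\ref{prop:energy}(a) and~\ref{prop:Z}, the density of $\pi_N$ has $L^p$ norm at most $C^N$ for some $p>1$. By H\"older's inequality, a sequence that is negligible near $\nu$ remains so when measured with $\pi_N$.

If $\Ent(\nu)=\infty$, or if $\psi\neq\phi_\nu$, the mass is therefore at most $e^{-RN}$, with $R$ as large as we like once $\mathcal N$ is small. In the second case this uses Theorem~\ref{thm:cost}. Now let $\psi=\phi_\nu$. By Proposition~\ref{prop:energy}, $|E_N-E(\nu)|\le\eps$ for $\nu_x$ near $\nu$, outside a negligible set. Sanov's theorem then bounds the mass by $e^{-N(\cG(\nu)-C\eps)}$. This proves (a).

(b) Under $\mu^{\otimes N}$ we have $\nu_x\to\mu$ in probability, and the density is at most $C^N$. So $E_N\to E(\mu)$ in probability, by Proposition~\ref{prop:energy}. The variables $E_N$ are uniformly bounded below. By Proposition~\ref{prop:Z} and Jensen's inequality, $\E\,e^{\gamma E_N}\le C$. Hence $\E E_N\to E(\mu)$.
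\end{proof}

\section{Global solutions of the limit equation}\label{sec:pde}

In this section we assume \ref{H1} and prove Theorem~\ref{thm:main}(i). Write $\phi=\phi_\mu$ and $b=\beta\phi+U$.

Let $\sigma>3$ be a non-integer. By Yau's theorem \cite{Yau}, Schauder estimates and the implicit function theorem, $\mu\mapsto\nabla\phi_\mu$ is a smooth map from positive probability densities of class $C^\sigma$ to $C^{\sigma+1}$ vector fields. The contraction principle, applied to
\begin{equation}\label{eq:duhamel}
\mu_t=P_{t-t_0}\mu_{t_0}-\int_{t_0}^tP_{t-s}\dive(\mu_s\nabla b_s)\,ds ,
\end{equation}
gives a unique smooth positive solution on a maximal interval $[0,T^*)$. It remains to bound $\log\mu_t$ in every $C^l$.

We work on $[0,T]$ with $T<T^*$, and no constant below depends on $T$. Unless stated otherwise, we use \eqref{eq:duhamel} with $t_0=(t-1)_+$. Its first term is then bounded in every $C^l$, because $\mu_0$ is smooth and $\mu_{t_0}$ has mass one.

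\subsection{Smallness of the drift}

Differentiating in time gives
\begin{equation}\label{eq:lyap}
\frac d{dt}\cG(\mu_t)=-\int|\nabla(\log\mu-b)|^2d\mu\le0 .
\end{equation}
So $\Ent(\mu_t)\le C$. By \ref{P2} and \ref{P3},
\begin{equation}\label{eq:expM}
\int e^{-M\phi_t}dV\le C_M\qquad\text{for every }M>0 .
\end{equation}

\begin{lemma}\label{lem:drift}
For every $\eps>0$ there is $C_\eps$ such that, for all $t$ and all smooth $g$,
\[
\|g\nabla b_t\|_{H^{-1/2}}\le\eps\|g\|_{H^{1/2}}+C_\eps\|g\|_2 .
\]
\end{lemma}

\begin{proof}
Use finitely many charts, each containing the closed ball $\overline{B(0,2)}$, such that the unit balls cover $X$. In a chart, let $v$ be the sum of $\phi_t$ and a local potential of $\omega$. For $|y|<1$, the function $S(r)=\sup_{B(y,r)}v$ is convex in $\log r$, and $S(1)\le C$. By \eqref{eq:expM}, $S(r)\ge\frac{2n}M\log r-C_M'$. So there is $r_M>0$ such that, for $r\le r_M$,
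\[
S(2r)-S(r)\le\frac{\log2}{\log(1/r)}\big(S(1)-S(r)\big)\le\frac{2n}M .
\]

The psh functions $w\le0$ on $B(0,2)$ with $\sup_{B(0,1)}w\ge-1$ are bounded in $L^1_{\rm loc}$. They are therefore bounded in $W^{1,3/2}_{\rm loc}$ \cite[Theorem~4.1.8]{Hor}. By homogeneity, every psh $w\le0$ satisfies
\[
\|\nabla w\|_{L^{3/2}(B(0,1))}\le C\,\big|\sup\nolimits_{B(0,1)}w\big| .
\]
Apply this to $w(z)=v(y+rz)-S(2r)$. After decreasing $r_M$, we obtain
\[
r\Big(\fint_{B(y,r)}|\nabla b|^{3/2}\Big)^{2/3}\le\frac CM\qquad\text{for }r\le r_M .
\]
In particular $\|\nabla b\|_{3/2}\le C$.

Let $Y=|\nabla b|\,\mathbf 1_{\{|\nabla b|>\Lambda\}}$. Then $\int Y^{4/3}\le C\Lambda^{-1/6}$. Choosing first $M$ and then $\Lambda$ large, we get $r\,(\fint_{B(y,r)}Y^{4/3})^{3/4}\le\eps$ on balls of all radii.

The fractional Fefferman--Phong inequality \cite[Theorem~1]{SW} states that this Morrey bound implies $\int Yg^2\le C\eps\|g\|_{H^{1/2}}^2$ on $\mathbb R^{2n}$. A fixed partition of unity transfers it to $X$. For a vector field $Z$, the Cauchy--Schwarz inequality gives
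\[
\Big|\int g\,\nabla b\cdot Z\,dV\Big|\le\Lambda\|g\|_2\|Z\|_2+C\eps\|g\|_{H^{1/2}}\|Z\|_{H^{1/2}} .\qedhere
\]
\end{proof}

\subsection{A priori estimates}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
\emph{Step 1: $\phi$ is H\"older continuous.} The function $\tilde\mu=e^{t/2}\mu$ satisfies
\[
\partial_t\tilde\mu+(\tfrac12-\Delta)\tilde\mu=e^{t/2}\big(\mu-\dive(\mu\nabla b)\big).
\]
For any $\eps'>0$ we have $\|\mu\|_2\le\eps'\|\mu\|_{H^{1/2}}+C_{\eps'}\|\mu\|_1$. So by Lemma~\ref{lem:drift}, the right-hand side has $H^{-3/2}$ norm at most $\eps\|\tilde\mu\|_{H^{1/2}}+C_\eps e^{t/2}$.

A positive self-adjoint operator on a Hilbert space has maximal $L^q$ regularity on the half-line for $1<q<\infty$ \cite{dS}. We apply this to $\frac12-\Delta$ on $H^{-3/2}$, with $q=8$:
\[
\|\tilde\mu\|_{L^8(0,t;H^{1/2})}\le C\eps\|\tilde\mu\|_{L^8(0,t;H^{1/2})}+C_\eps e^{t/2}.
\]
For small $\eps$ the first term on the right is absorbed. Hence $\|\mu\|_{L^8((t-1)_+,t;H^{1/2})}\le C$. Then \eqref{eq:duhamel}, Lemma~\ref{lem:drift} and H\"older's inequality give
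\[
\|\mu_t\|_2\le C+C\int_{t_0}^t(t-s)^{-3/4}\|\mu_s\|_{H^{1/2}}\,ds\le C .
\]
An $L^2$ bound on $\MA(\phi)$ gives a uniform H\"older bound on $\phi$ \cite{Kol,DDG}. So $\|\phi_t\|_{C^\alpha}\le C$ for some $\alpha\in(0,1)$.

\emph{Step 2: $\log\mu$ is bounded.} We have $\Delta\phi\ge-C$ and $\Delta e^\phi=e^\phi(\Delta\phi+|\nabla\phi|^2)$. Hence $|\nabla b|^2\le C(\Delta e^\phi+C)$. This gives $\|\nabla b\|_2\le C$ and, by \eqref{eq:holder},
\begin{equation}\label{eq:kato}
\|P_\tau|\nabla b|^2\|_\infty+\|P_\tau\Delta b\|_\infty\le C\tau^{\alpha/2-1}.
\end{equation}
The Cauchy--Schwarz inequality and the bound on $\int|\nabla p_\tau|^2/p_\tau$ now give
\[
\|P_\tau\dive(\mu\nabla b)\|_\infty\le C\tau^{\alpha/4-1}\|\mu\|_\infty .
\]
Use \eqref{eq:duhamel} with $t_0=(t-\tau_0)_+$. Then $\sup_t\|\mu_t\|_\infty\le C_{\tau_0}+C\tau_0^{\alpha/4}\sup_t\|\mu_t\|_\infty$. A small $\tau_0$ gives $\mu\le C$.

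The function $F=\log\mu$ satisfies
\[
\partial_tF-\Delta F=|\nabla F|^2-\nabla F\cdot\nabla b-\Delta b\ \ge\ \tfrac12|\nabla F|^2-\tfrac12|\nabla b|^2-\Delta b .
\]
Since $\mu\le C$, the set $\{\mu\ge\frac12\}$ has measure bounded below. So whenever $\int F\le-\log2$, Poincar\'e's inequality gives
\[
\frac d{dt}\int F\,dV\ge c\Big(\int F\,dV+\log2\Big)^2-C .
\]
Hence $\int F\ge-C$, and $\|F\|_1\le C$. Duhamel's formula for $F$ from time $(t-1)_+$, together with \eqref{eq:kato}, yields $F\ge-C$.

\emph{Step 3: bounds in $C^{3/2}$.} Let $A=1+\sup_{[0,T]}\|\mu\|_{C^{3/2}}$ and $B=1+\sup_{[0,T]}\|\phi\|_{C^{3/2}}$. By \eqref{eq:schauder} and interpolation with the $L^\infty$ bounds,
\[
A\le C\big(1+\sup\|\mu\nabla b\|_{C^{1/2}}\big)\le C\big(B+A^{1/3}B^{2/3}\big).
\]
So $A\le CB$. Fix a time and put $G=\log\mu-\phi$. Then $\MA(\phi)=e^{\phi+G}$, with $\|G\|_\infty\le C$ and $\|G\|_{C^{3/2}}\le CB$.

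For $0<\theta\le1$, let $\chi\in\cH$ solve $\MA(\chi)=e^{\chi+P_\theta G}$ \cite{Yau}. The maximum principle and \eqref{eq:holder} give
\[
\|\chi\|_\infty\le C,\qquad\|\chi-\phi\|_\infty\le\|P_\theta G-G\|_\infty\le CB\theta^{3/4},\qquad\|\Delta P_\theta G\|_\infty\le CB\theta^{-1/4}.
\]
Put $S=\mathrm{tr}_\omega\omega_\chi$ and $S'=\mathrm{tr}_{\omega_\chi}\omega$. Since $\MA(\chi)$ is bounded above and below, $c\le S\le C(S')^{n-1}$. The Aubin--Yau inequality \cite{Yau} reads
\[
\mathrm{tr}_{\omega_\chi}dd^c\log S\ge\frac{\mathrm{tr}_\omega dd^c(\chi+P_\theta G)-C}{S}-C_0S' .
\]
We have $\mathrm{tr}_{\omega_\chi}dd^c\chi=n-S'$ and $\mathrm{tr}_\omega dd^c\chi\ge-n$. So at a maximum point of $\log S-(C_0+1)\chi$,
\[
S'\le C+CB\theta^{-1/4}/S .
\]
It follows that $S\le C(B\theta^{-1/4})^\kappa$ at that point, where $\kappa=1-1/n$. Since $\chi$ is bounded, the same bound holds on $X$. Thus $\|\Delta\chi\|_\infty\le C(B\theta^{-1/4})^\kappa$.

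Given $\tau,\eps\in(0,1]$, take $\theta=\eps\tau$. Then
\[
\tau^{1/4}\|\Delta P_\tau\phi\|_\infty\le C\tau^{-3/4}\|\phi-\chi\|_\infty+\tau^{1/4}\|\Delta\chi\|_\infty\le C\eps^{3/4}B+C_\eps B^\kappa .
\]
By \eqref{eq:holder}, $B\le C\eps^{3/4}B+C_\eps B^\kappa$. Since $\kappa<1$, a small $\eps$ gives $B\le C$, and then $A\le C$.

\emph{Step 4: higher regularity.} Chen and He \cite{CH} proved that, for $p>2n$, a bound on $\log\MA(\phi)$ in $W^{1,p}$ implies a bound on $\phi$ in $W^{3,p}$. For $n=1$ this is linear elliptic theory. So $\phi$ is bounded in $C^{5/2}$, and the Monge--Amp\`ere equation is uniformly elliptic. By \eqref{eq:schauder}, $\mu$ is bounded in $C^{5/2}$. Elliptic Schauder estimates then bound $\phi$ in $C^{9/2}$. Repeating the last two steps bounds all derivatives, so $T^*=\infty$.
\end{proof}

The right-hand side of \eqref{eq:lyap} is integrable on $[0,\infty)$ and has a bounded derivative, so it tends to zero. Every limit point of $\mu_t$ as $t\to\infty$ is therefore stationary. Under \ref{H2}, $\mu_t\to\mu_\infty$ in $C^\infty$.

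\section{Convergence of the particle system}\label{sec:conv}

Assume \ref{H1}. Let $\cM$ be the closure of $\{\mu_t:t\ge0\}$ in $C^\infty(X)$. It is a compact set of positive densities, and all constants in this section are uniform over it.

For $\mu\in\cM$, let $\varphi\in\cH$ satisfy $\MA(\varphi)=\mu$ and $\cE(\varphi)=0$. Define $W$, $a$ and $\Delta_\mu$ by
\[
W=\log\mu-\beta\varphi-U,\qquad a\mu=\dive(\mu\nabla W),\qquad\Delta_\mu\chi=\mathrm{tr}_{\omega_\varphi}dd^c\chi .
\]
Along the flow we have
\begin{equation}\label{eq:flow}
\partial_t\log\mu=a=\Delta_\mu\partial_t\varphi,\qquad\int\partial_t\varphi\,d\mu=0,\qquad\partial_tW=a-\beta\partial_t\varphi .
\end{equation}
For $\psi\in\PSH$, put $u=\psi-\varphi-\int(\psi-\varphi)\,d\mu$. We write $u_\nu$ when $\psi=\phi_\nu$, and $u_x$ when $\psi=\psi_x$. Fix $r=2+1/n$, so that $H^1$ embeds compactly in $L^r$.

\subsection{The potential near a smooth density}

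For $\nu$ of finite entropy, set
\[
K(\nu)=E(\nu)+\int\varphi\,d\nu,\qquad I(\nu)=\int u_\nu\,d(\mu-\nu).
\]
These are Aubin's functionals $I-J$ and $I$ relative to $\omega_\varphi$. They satisfy $0\le\frac1{n+1}I\le K\le I$. By the definitions,
\begin{equation}\label{eq:modul}
\cG(\nu)-\int W\,d\nu=\Ent(\nu|\mu)+\beta K(\nu).
\end{equation}

\begin{lemma}\label{lem:lin}
We have $\|u_\nu\|_{H^1}^2\le CI(\nu)$. For smooth $\chi$,
\[
\Big|\int\chi\,d(\nu-\mu)-\int u_\nu\,\Delta_\mu\chi\,d\mu\Big|\le C\|\chi\|_{C^2}I(\nu),\qquad\Big|\int\chi\,d(\nu-\mu)\Big|^2\le C\|\chi\|_{C^2}^2I(\nu).
\]
\end{lemma}

\begin{proof}
The operator $\MA$ and the functional $I$ are continuous along decreasing sequences of finite energy potentials. So we may assume that $u=u_\nu$ is smooth. Put $\omega'=\omega_\varphi+dd^cu$. Up to a positive constant,
\[
I=\sum_{j=0}^{n-1}\int du\wedge d^cu\wedge\omega_\varphi^j\wedge\omega'^{\,n-1-j}.
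\]
The term $j=n-1$ gives the first claim. Next,
\[
\omega'^{\,n}-\omega_\varphi^n-n\,dd^cu\wedge\omega_\varphi^{n-1}=(dd^cu)^2\wedge\Xi,\qquad\Xi=\sum_{j=0}^{n-2}(j+1)\,\omega_\varphi^j\wedge\omega'^{\,n-2-j}.
\]
Integration by parts gives $\int\chi\,(dd^cu)^2\wedge\Xi=-\int du\wedge d^cu\wedge dd^c\chi\wedge\Xi$. Since $\pm dd^c\chi\le C\|\chi\|_{C^2}\,\omega_\varphi$, the second claim follows. The third follows from the first two if $I\le1$, and is trivial otherwise.
\end{proof}

When $\beta<0$, the right-hand side of \eqref{eq:modul} can be negative. A penalty on finitely many moments repairs this. Fix $\gamma$ with $\max(0,-\beta)<\gamma<\delta$, and a sequence $(\chi_l)$ of smooth functions that is dense in $C^2(X)$. Put
\[
\Theta_m(\nu)=\sum_{l\le m}\Big(\int\chi_l\,d(\nu-\mu)\Big)^2 .
\]

\begin{lemma}\label{lem:coer}
There is $m$ such that $\gamma K(\nu)\le\Ent(\nu|\mu)+m\Theta_m(\nu)$ for all $\mu\in\cM$ and all $\nu$ of finite entropy.
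\end{lemma}

\begin{proof}
Otherwise, for each $m$ there are $\mu^m\in\cM$ and $\nu^m$ such that, with $\mu^m$ as reference density,
\begin{equation}\label{eq:contra}
\Ent(\nu^m|\mu^m)+m\Theta_m(\nu^m)<\gamma K(\nu^m).
\end{equation}
Along a subsequence, $\mu^m\to\mu$ in $\cM$. Write $u_m=u_{\nu^m}$ and $I_m=I(\nu^m)>0$.

Apply \ref{P4} with an exponent in $(\gamma,\delta)$. It shows that the entropies and energies of the $\nu^m$ are bounded. Hence $\Theta_m(\nu^m)\to0$ and $\nu^m\to\mu$. By \ref{P2}, $u_m\to0$ in $L^1$ and $I_m\to0$. By \ref{P3}, $e^{2\gamma|u_m|}$ is bounded in every $L^p$.

Now use \eqref{eq:gibbs}, \eqref{eq:contra} and $\int u_m\,d\mu^m=0$:
\[
2\gamma I_m\le\Ent(\nu^m|\mu^m)+\log\int e^{-2\gamma u_m}d\mu^m\le\gamma I_m+C\int u_m^2e^{2\gamma|u_m|}dV\le\gamma I_m+C\|u_m\|_r^2 .
\]
So $\|u_m\|_r^2\ge cI_m$. The sequence $u_m/\sqrt{I_m}$ is bounded in $H^1$. It therefore has a limit point $\tilde u\ne0$ in $L^r$, and $\int\tilde u\,d\mu=0$.

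By \eqref{eq:contra}, $\Theta_m(\nu^m)\le\gamma I_m/m$. Divide the linearization estimate of Lemma~\ref{lem:lin} by $\sqrt{I_m}$ and pass to the limit. We get $\int\tilde u\,\Delta_\mu\chi_l\,d\mu=0$ for every $l$. So $\tilde u$ is constant, hence zero, which is a contradiction.
\end{proof}

We fix this $m$ and write $\Theta=m\Theta_m$. By \eqref{eq:modul},
\begin{equation}\label{eq:coer}
\cG(\nu)-\int W\,d\nu+\Theta(\nu)\ge\frac{\gamma+\beta}{n+1}\,I(\nu).
\end{equation}

\subsection{An inequality for one player}

In the next lemma, $g^2e^{\beta u}\mu$ stands for the law of one player given the positions of the others. The error term contains no derivative of $u$. This matters because $\nabla\psi_x$ is not in $L^2$.

\begin{lemma}\label{lem:player}
Let $\psi\in\PSH$ be such that $\eta=e^{\beta u}$ is integrable. Let $g$ be smooth with $\int g^2\eta\,d\mu=1$. Set
\[
D=4\int|\nabla g|^2\eta\,d\mu,\qquad Q=-\int\big(2g\nabla g\cdot\nabla W+ag^2\big)\eta\,d\mu .
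\]
Then $Q\le\frac12D-\beta\int ua\,d\mu+C\|u\|_r^2$.
\end{lemma}

\begin{proof}
We always have $|Q|\le C(1+\sqrt D)$ and $|\int ua\,d\mu|\le C$. So for any fixed $\eps_0>0$, the claim holds when $\|u\|_r\ge\eps_0$.

Choose $q<2$ with $W^{1,q}\subset L^r$, and let $M=\max\big(\frac q{2-q},\frac{2r}{r-2}\big)$. Let $\kappa\in(0,1)$, to be fixed at the end. By \ref{P3} and the compactness of $\cM$, there is $\eps_0\le\kappa$ such that $\|u\|_r<\eps_0$ implies $\|\eta^{\pm1}-1\|_M\le\kappa$. We assume this from now on. The constants below do not depend on $\kappa$.

H\"older's inequality gives
\begin{equation}\label{eq:eta}
\int\Big((\eta-1)^2+\frac{(\eta-1)^2}\eta+|\eta-1-\beta u|\Big)d\mu\le C\|u\|_r^2 .
\end{equation}
Write $g=\bar g+z$ with $\bar g=\int g\,d\mu$. Then $\bar g^2\le\int\eta^{-1}d\mu\le C$. The Sobolev--Poincar\'e and H\"older inequalities give
\begin{equation}\label{eq:z}
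\|z\|_r^2\le C\|\nabla g\|_q^2\le CD,\qquad\int|\eta^{\pm1}-1|\,z^2d\mu\le C\kappa D .
\end{equation}
From $1=\bar g^2+\int z^2d\mu+\int g^2(\eta-1)d\mu$ we deduce $|\bar g^2-1|\le C(\|u\|_r+D)$. Since $g^2-1=\bar g^2-1+2\bar gz+z^2$, it follows that
\begin{equation}\label{eq:g2}
\int|\eta-1|\,|g^2-1|\,d\mu\le C\|u\|_r\big(\|u\|_r+D+\sqrt D\big)+C\kappa D .
\end{equation}

We have $(2g\nabla g\cdot\nabla W+ag^2)\mu=\dive(g^2\mu\nabla W)$, which has integral zero. So we may replace $\eta$ by $\eta-1$ in the definition of $Q$. Note that $(\eta-1)^2/\eta=(\eta-1)+(\eta^{-1}-1)$. By Young's inequality, \eqref{eq:eta} and \eqref{eq:z},
\[
\Big|\int2g\nabla g\cdot\nabla W\,(\eta-1)\,d\mu\Big|\le\frac D8+C\int\frac{(\eta-1)^2}\eta(1+z^2)\,d\mu\le\Big(\frac18+C\kappa\Big)D+C\|u\|_r^2 .
\]
By \eqref{eq:eta} and \eqref{eq:g2},
\[
-\int ag^2(\eta-1)\,d\mu\le-\beta\int ua\,d\mu+\Big(\frac18+C\kappa\Big)D+C\|u\|_r^2 .
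\]
Add these two estimates and take $\kappa$ small.
\end{proof}

\subsection{Propagation of chaos}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)} and \textup{(iii)}]
A subscript $t$ indicates that the reference density is $\mu_t$. Define
\[
\cF_N(t)=\cG_N(\rho_t^N)-\E_t\int W_t\,d\nu_x+\E_t\Theta_t(\nu_x),\qquad H_N(t)=\frac1N\Ent(\rho^N_t|\mu_t^{\otimes N}).
\]
By Theorem~\ref{thm:gamma}(b), the law of large numbers and \eqref{eq:modul} with $\nu=\mu_0$, we have $\cF_N(0)\to0$.

\emph{Step 1: $\cF_N$ controls $H_N$.} Put $K_N(x)=E_N(x)+\int\varphi_t\,d\nu_x$. Then
\[
\cF_N=H_N+\beta\,\E_tK_N+\E_t\Theta_t .
\]
Choose $\theta\in(0,1)$ so small that $\beta'=\beta/(1-\theta)>-\gamma$. Apply Theorem~\ref{thm:gamma}(a) at the parameter $\beta'$, with
\[
\Phi(\nu,\psi)=\int(\log\mu_t-\beta'\varphi_t-U)\,d\nu-\Theta_t(\nu).
\]
The infimum there is nonnegative by Lemma~\ref{lem:coer}. So $H_N+\beta'\E_tK_N+\E_t\Theta_t\ge-o(1)$. Multiply this by $1-\theta$ and subtract it from $\cF_N$. We obtain
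\begin{equation}\label{eq:HF}
\theta H_N(t)\le\cF_N(t)+o(1),\qquad\text{uniformly in }t\ge0 .
\end{equation}

\emph{Step 2: evolution of $\cF_N$.} Inequalities for time derivatives are meant in integrated form. Let $\zeta=\xi_N-\nabla W(x_N)$. By \eqref{eq:diss}, \eqref{eq:weak}, \eqref{eq:flow} and symmetry,
\begin{align*}
\frac d{dt}\Big(\cG_N(\rho_t^N)-\E_t\int W\,d\nu_x\Big)&\le-\E_t|\xi_N|^2+\E_t\big[\nabla W(x_N)\cdot\xi_N-\partial_tW(x_N)\big]\\
&=-\E_t|\zeta|^2-\E_t\big[\nabla W(x_N)\cdot\zeta+a(x_N)\big]+\beta\,\E_t\int\partial_t\varphi\,d\nu_x .
\end{align*}

Given $x_1,\dots,x_{N-1}$, the law of $x_N$ is proportional to $h_te^{\beta\psi_x+U}dV$. It thus equals $g^2e^{\beta u_x}\mu$, where $g$ is a constant multiple of $\sqrt{h_t}\,e^{-W/2}$, and $2\nabla g=g\zeta$. The quantities $D$ and $Q$ of Lemma~\ref{lem:player} are the conditional expectations of $|\zeta|^2$ and of $-(\nabla W\cdot\zeta+a)$. Integrating the lemma over the other players gives
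\[
-\E_t\big[\nabla W(x_N)\cdot\zeta+a(x_N)\big]\le\tfrac12\E_t|\zeta|^2+\E_t\Big[-\beta\int u_xa\,d\mu+C\|u_x\|_r^2\Big].
\]
The lemma proves this when $\sqrt{h_t}$ is smooth. Each term is a continuous quadratic form in $\sqrt{h_t}$ on the domain of the Dirichlet form, so the inequality holds in general.

For the penalty, put
\[
\vartheta_l(\nu)=\int\chi_l\,d(\nu-\mu),\qquad\vartheta_l'(\nu)=\int\nabla\chi_l\cdot\nabla W\,d(\nu-\mu).
\]
By \eqref{eq:weak} and symmetry,
\[
\frac d{dt}\E_t\Theta_t=-2m\sum_{l\le m}\E_t\Big[\vartheta_l(\nu_x)\big(\nabla\chi_l(x_N)\cdot\zeta+\vartheta_l'(\nu_x)\big)\Big]\le\tfrac12\E_t|\zeta|^2+C\,\E_t\sum_{l\le m}\big(\vartheta_l^2+\vartheta_l'^2\big).
\]
When we add the three estimates, the terms in $\E_t|\zeta|^2$ cancel. This leaves
\begin{equation}\label{eq:FR}
\cF_N(t)\le\cF_N(0)+\int_0^t\E_sR_s(\nu_x,\psi_x)\,ds ,
\end{equation}
where
\[
R_t(\nu,\psi)=\beta\int\partial_t\varphi\,d\nu-\beta\int ua\,d\mu+C\Big(\|u\|_r^2+\sum_{l\le m}\big(\vartheta_l(\nu)^2+\vartheta_l'(\nu)^2\big)\Big).
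\]

\emph{Step 3: bounded times.} The functions $R_t$ form a relatively compact family of continuous functions on $\Prob\times\PSH$. Take $\psi=\phi_\nu$. Apply Lemma~\ref{lem:lin} with $\chi=\partial_t\varphi$ and use \eqref{eq:flow}. The first two terms of $R_t$ then cancel up to an error $CI(\nu)$. The same lemma bounds the remaining terms by $CI(\nu)$. By \eqref{eq:coer}, there is $C_*>0$ such that
\[
R_t(\nu,\phi_\nu)\le C_*\Big(\cG(\nu)-\int W_t\,d\nu+\Theta_t(\nu)\Big).
\]
Apply Theorem~\ref{thm:gamma}(a) with $\Phi=R_t/C_*+\int W_t\,d\nu-\Theta_t$. It gives $\E_tR_t\le C_*\cF_N(t)+o(1)$, uniformly in $t$. By \eqref{eq:FR} and Gronwall's lemma,
\begin{equation}\label{eq:finite}
\limsup_{N\to\infty}\ \sup_{t\le T}\cF_N(t)\le0\qquad\text{for every }T .
\end{equation}
Together with \eqref{eq:HF}, this proves (ii).

\emph{Step 4: all times.} Assume \ref{H2}. We showed in Section~\ref{sec:pde} that $\mu_t\to\mu_\infty$. The function $W_\infty$ is constant, and by \eqref{eq:modul} it equals $\cG(\mu_\infty)=\min\cG$. Put
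\[
e(T)=\sup_{t\ge T}\big(\|W_t-W_\infty\|_\infty+\|\Theta_t-\Theta_\infty\|_\infty\big),
\]
which tends to $0$ as $T\to\infty$. For $t\ge T$, \eqref{eq:diss} and \eqref{eq:finite} give
\[
\cG_N(\rho_t^N)\le\cG_N(\rho_T^N)\le\min\cG+e(T)+o(1).
\]

Let $\eps>0$. Since $\cG$ is lower semicontinuous with unique minimizer $\mu_\infty$, there is $C_\eps>0$ such that $\Theta_\infty\le\eps+C_\eps(\cG-\min\cG)$. Theorem~\ref{thm:gamma}(a) with $\Phi=\Theta_\infty/C_\eps$ gives $\E_t\Theta_\infty\le\eps+C_\eps e(T)+o(1)$ for $t\ge T$. Hence
\[
\sup_{t\ge T}\cF_N(t)\le\eps+(2+C_\eps)\,e(T)+o(1).
\]
Combine this with \eqref{eq:finite}, and let $N\to\infty$, then $T\to\infty$, then $\eps\to0$. By \eqref{eq:HF}, this proves (iii).
\end{proof}

\section{Conclusion}\label{sec:concl}

Above the stability threshold, the particle system has a smooth mean field limit for all time, and this limit constructs the K\"ahler--Einstein metric when that metric is unique. The following questions are not settled here.
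\begin{itemize}
\item We obtain no rate in $N$, because Theorem~\ref{thm:cost} is proved by compactness.
\item The case $\beta=-\delta$ is excluded. It includes K\"ahler--Einstein Fano manifolds with nonzero holomorphic vector fields. The moment constraint of \cite{ABS} suggests a modified dynamics for them.
\item For $\beta<-\delta$, we do not know which solutions of \eqref{eq:pde} blow up, or whether the blow-up is related to a valuation computing $\delta$.
\end{itemize}

\appendix
\section{The bound on the partition function}\label{app}

We use H\"ormander's estimate in the following form \cite{Bl}. Let $\Omega\subset\mathbb C^d$ be pseudoconvex, $w$ psh on $\Omega$, and $\alpha$ a smooth $\bar\partial$-closed $(0,1)$-form. Suppose that $i\bar\alpha\wedge\alpha\le H\,i\partial\bar\partial w$ with $H\ge0$ locally bounded. Then $\bar\partial v=\alpha$ has a solution with $\int|v|^2e^{-w}d\lambda\le\int He^{-w}d\lambda$, where $\lambda$ is Lebesgue measure.

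\begin{proof}[Proof of Proposition~\ref{prop:Z}]
Fix $\gamma'\in(\gamma,\delta)$.

\emph{Step 1: a fixed level.} Given $t$, put $R=\gamma'(t-1)-C_{\gamma'}$, with $C_{\gamma'}$ from \ref{P4}. We claim that each $\nu\in\Prob$ has a neighbourhood $\mathcal U$ such that $\{\nu_x\in\mathcal U,\ E_N\ge t\}$ has probability at most $e^{-RN}$ for large $N$. If $\Ent(\nu)>R$, this is Sanov's theorem. Otherwise $E(\nu)\le t-1$, and it follows from Proposition~\ref{prop:energy}(b). By compactness, there is $C$ independent of $t$ such that
\begin{equation}\label{eq:level}
dV^{\otimes N}\{E_N\ge t\}\le e^{-(\gamma't-C)N}\qquad\text{for }N\ge N(t).
\end{equation}

\emph{Step 2: from one level to all levels.} Choose finitely many charts, each defined near the closed unit polydisc, such that the polydiscs of radius $\frac12$ cover $X$. On each, choose a frame of $L$ with squared norm $e^{-g}$, where $-C_0\le g\le-2$. A product of $N$ charts is the unit polydisc $\Omega\subset\mathbb C^d$, with $d=nN$. On $\Omega$, the measures $\lambda$ and $dV^{\otimes N}$ agree up to a factor $C^N$.

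The function $u=f_N+\sum_ig(x_i)$ is $\frac1k\log|F|^2$ for a holomorphic $F$, and $f_N-C_0N\le u\le f_N$. Proposition~\ref{prop:energy}(a) with $\chi=0$ gives $f_N\le N$, hence $u\le-1$, for large $N$. By \eqref{eq:level},
\[
\lambda\{u\le-tN\}\le e^{-(\gamma't-C_1)N},
\]
with $C_1$ independent of $t$ and of the charts chosen. Fix $t>0$ so large that $(\gamma'-\gamma)t-C_1\ge3n$.

Let $\theta$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$, with $0\le\theta'\le2$. The function $\zeta=\theta(u+tN)$ is smooth on $\Omega$. The weight $w=\gamma u-\log(-u)$ is psh, and it satisfies
\[
i\partial\bar\partial w\ge u^{-2}\,i\partial u\wedge\bar\partial u,\qquad e^{-w}\ge e^{-\gamma u}\ge1 .
\]
Apply H\"ormander's estimate with $\alpha=\bar\partial\zeta$ and $H=\theta'(u+tN)^2u^2$. For large $N$, it gives $v$ such that $G=\zeta-v$ is holomorphic and
\[
\int|v|^2e^{-\gamma u}d\lambda\le4(tN+1)^3e^{\gamma(tN+1)}\lambda\{u\le-tN\}\le e^{-2d}.
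\]
It follows that
\[
\int|G-1|^2d\lambda\le2\lambda\{u\le-tN\}+2\int|v|^2d\lambda\le4e^{-2d}.
\]
By the mean value inequality, $|G-1|^2\le4(4/\pi)^de^{-2d}\le\frac14$ on $\frac12\Omega$. So $1\le4|G|^2\le8(\zeta^2+|v|^2)$ there. Since $\zeta$ vanishes where $u\le-tN-1$,
\[
\int_{\frac12\Omega}e^{-\gamma f_N}d\lambda\le\int_{\frac12\Omega}e^{-\gamma u}d\lambda\le8\pi^de^{\gamma(tN+1)}+8\le C^N .
\]
There are at most $C^N$ products of charts, and summing over them completes the proof.
\end{proof}

\end{document}
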